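\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bb}{\bar\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\negl}{\mathfrak o}
\renewcommand{\div}{\operatorname{div}}

\title[Hydrodynamic limits of anharmonic crystals]
{Hydrodynamic limits of anharmonic crystals\\ with non-convex energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive nonlinear adiabatic thermoelasticity in dimension $d\ge2$ from Newton's equations for a lattice with non-convex interactions, perturbed by rare random collisions.
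The limit holds while the macroscopic solution is smooth and thermodynamically stable, and we verify stability for frame indifferent crystals at low temperature and small strain.
We also prove the hydrodynamic limit of the $\nabla\phi$ interface model for non-convex potentials, at every temperature and for all times.
\end{abstract}

\maketitle

\section{Introduction}
A lattice of atoms with anharmonic interactions is the basic microscopic model of an elastic solid.
On large scales and at positive temperature its motion is expected to obey the equations of thermoelasticity, with constitutive functions given by equilibrium statistical mechanics.
For one-dimensional chains with a conservative noise this was proved, before shocks, by Braxmeier-Even and Olla \cite{BO}.
They use the relative entropy method \cite{Yau}, which Olla, Varadhan and Yau \cite{OVY} had applied to gases.

We study the problem in dimension $d\ge 2$. The atom labelled $x\in\Z^d$ has position $y_x\in\R^m$ and momentum $p_x\in\R^m$; elasticity corresponds to $m=d$.
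Fix $r\ge1$, let $R=\{0,\dots,r\}^d$, and let $U:(\R^m)^R\to[0,\infty)$ be unchanged when the same vector is added to all its arguments.
We write $U_x=U((y_{x+a})_{a\in R})$ and $\partial_aU_x=\partial U_x/\partial y_{x+a}$. Newton's equations read
\begin{equation}\label{eq:newton}
\dot y_x=p_x,\qquad \dot p_x=f_x:=-\sum_{a\in R}\partial_aU_{x-a}.
\end{equation}
With $\nabla y_x$ the matrix whose columns are $y_{x+e_j}-y_x$, our standing assumption is
\begin{equation}\label{eq:U}
U\in C^2,\qquad \sup|D^2U|<\infty,\qquad U_0\ge c|\nabla y_0|^2-C\quad\text{for some }c>0.
\end{equation}
No convexity is required. The energy, stress and energy flux at a site are
\begin{equation}\label{eq:currents}
\mathsf e_x=\tfrac12|p_x|^2+U_x,\qquad s_x=\sum_a\partial_aU_x\otimes a,\qquad q_x=\sum_a(\partial_aU_x\cdot p_{x+a})\,a .
\end{equation}
As in \cite{OVY,BO} we add a noise that conserves momentum and energy. Each pair of nearest neighbours $x,z$ collides at rate $\gamma$, and a collision replaces $p_x,p_z$ by
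\begin{equation}\label{eq:coll}
\tfrac12(p_x+p_z)\pm\tfrac12O(p_x-p_z),\qquad O\text{ uniformly distributed in }O(m).
\end{equation}
On space and time scales of order $N\to\infty$, the expected equations for the deformation gradient $F$, the velocity $v$ and the inverse temperature $\beta$ are
\begin{equation}\label{eq:TE}
\partial_tF=\nabla v,\qquad \partial_tv=\div\Sigma,\qquad \partial_t\big(\tfrac12|v|^2+\Phi_\beta\big)=\div(\Sigma^Tv).
\end{equation}
Here
\begin{equation}\label{eq:const}
\Phi(F,\beta)=\Psi(F,\beta)+\frac m2\log\frac{\beta}{2\pi},\qquad \Sigma=\frac1\beta\Phi_F,
\end{equation}
and $\Psi/\beta$ is the configurational free energy per atom.

The main goal of this paper is to derive \eqref{eq:TE} from \eqref{eq:newton} and \eqref{eq:coll}.
In several dimensions, nonlinear elastodynamics has been obtained from lattice dynamics at zero temperature \cite{EM,OT}.
At positive temperature the results known to us are static \cite{KL,CGR,ABKM}.
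Two obstacles separate this case from the chain.
First, the Gibbs measures are not product measures, and they need not be determined by $F$ and $\beta$ \cite{BK}.
Second, $\Psi$ is in general only quasiconvex in $F$, so the relative entropy of \eqref{eq:TE} has no sign.

For the second obstacle we use an idea of Giesselmann and Tzavaras \cite{GT}, who treated the Euler--Korteweg system with non-convex energy.
They observed that a relative energy may fail to be coercive, provided the failure is of lower order than a coercive gradient term.
One corrects the relative energy by a lower order term and computes the evolution of the correction from the kinematic equation alone, which in their case is conservation of mass.
Here the correction is the mean square distance between the atoms and the macroscopic motion, and the kinematic equation is $\dot y=p$.
For the continuum equations of elasticity, related mechanisms appear in \cite{Daf} and, under quasiconvexity, in \cite{KS,GVK}.
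We carry the argument out for the entropy of the particle system.

For the first obstacle we do not classify Gibbs measures.
We show that all stationary Gibbs measures, however many there are, have the stress and the energy predicted by $\Psi$ wherever $\Psi$ is differentiable.

The outcome is Theorem \ref{thm:main}. It gives convergence to \eqref{eq:TE} while the solution is smooth and stays where $\Psi$ is $C^3$ and strictly quasiconvex.
This condition concerns equilibrium only and plays the role of the absence of phase transitions in \cite{OVY}.
With the help of \cite{ABKM} we verify it for frame indifferent crystals at small strain and small, fixed temperature.
The noise may be very weak, since we only need $N\gamma\to\infty$. We do not treat shocks, boundaries or the case $\gamma=0$.

Our second goal concerns the overdamped dynamics with $m=1$, known as the Ginzburg--Landau $\nabla\phi$ interface model.
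Funaki and Spohn \cite{FS} proved its hydrodynamic limit for uniformly convex potentials; rates are given in \cite{AD}.
Deuschel, Nishikawa and Vignaud \cite{DNV} allowed non-convex potentials when the extremal Gibbs measure of each slope is unique and the surface tension is strictly convex, as happens in a high temperature regime.
Our identification of the stress makes both conditions unnecessary. Theorem \ref{thm:grad} gives the limit on the torus at every temperature.

The paper is organized as follows. Section \ref{sec:free} constructs the free energy and identifies the stress of Gibbs measures.
Section \ref{sec:rel} introduces the relative energy. In section \ref{sec:main} we correct it and derive thermoelasticity.
Section \ref{sec:grad} treats the interface model, and section \ref{sec:low} verifies stability at low temperature.

\section{Free Energy}\label{sec:free}
The existence and quasiconvexity of the free energy are due to Koteck\'y and Luckhaus \cite{KL}.
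We need some uniformity in the boundary values, so we include proofs.

Assumption \eqref{eq:U} and $U\ge0$ give $|DU|^2\le CU$, and translation invariance gives $\sum_a\partial_aU_x=0$.
We identify a matrix $F$ with the configuration $x\mapsto Fx$, and write $\tau_x$ for lattice shifts. For $\ell>r$ let
\[
B_\ell=\{0,\dots,\ell-1\}^d,\qquad B_\ell^\circ=\{r,\dots,\ell-1\}^d,\qquad g^\ell_x=\ell^{-d}\sum_{z\in B_\ell}g_{x+z}
\]
for any field $g$. We omit the index $x=0$ and put $F^\ell=(\nabla y)^\ell$.
Let $|y|_\ell^2$ be $\ell^{-d}$ times the sum of $|y_x-y_z|^2$ over nearest neighbour pairs in $B_{\ell+r}$. Define
\begin{equation}\label{eq:Psil}
\Psi_\ell(y,\beta)=-\ell^{-d}\log\int\exp\big(-\beta\ell^dU^\ell(y+u)\big)\,du,\qquad
D^\ell(y)=\min_u|y+u-F^\ell|_\ell ,
\end{equation}
where $u$ ranges over functions vanishing outside $B_\ell^\circ$.
None of $\Psi_\ell$, $F^\ell$, $D^\ell$ depends on the values of $y$ in $B^\circ_\ell$.
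If $[\,\cdot\,]$ denotes the mean with respect to the normalized integrand in \eqref{eq:Psil}, Jensen's inequality and Taylor's formula give, for every matrix $A$ and $\beta'>0$,
\begin{equation}\label{eq:jensen}
\Psi_\ell(y+A,\beta')\le\Psi_\ell(y,\beta)+(\beta'-\beta)[U^\ell]+\beta'[s^\ell]:A+C\beta'|A|^2 .
\end{equation}

We will often pack $\lfloor n/\ell\rfloor^d$ blocks $b+B_\ell$, $b\in\ell\Z^d$, into a cube or torus of side $n$.
The sites outside all the interiors $b+B^\circ_\ell$ form the \emph{skeleton}.
The energy $U^\ell_b$ depends only on the skeleton and on the interior of its own block.
On the torus the skeleton is a union of coordinate hyperplanes, and it is connected because $d\ge2$.

\begin{lemma}\label{lem:free}
Let $\beta$ range over a compact subset of $(0,\infty)$.

\noindent (i) With constants independent of $\ell$ and $y$,
\[
1+c|F^\ell|^2\le\Psi_\ell+C_1\le C(1+|y|_\ell^2),\qquad 0\le\partial_\beta\Psi_\ell=[U^\ell]\le C(\Psi_\ell+C_1),
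\]
and $y\mapsto(\Psi_\ell+C_1)^{1/2}$ is $C$-Lipschitz for the seminorm $|\cdot|_\ell$.

\noindent (ii) The limit $\Psi(F,\beta)=\lim_\ell\Psi_\ell(F,\beta)$ exists locally uniformly. It is quasiconvex and semiconcave in $F$.

\noindent (iii) The same limit is obtained if $u$ ranges over $\ell$-periodic functions with $u_0=0$.
\end{lemma}

\begin{proof}
(i) The map $u\mapsto(u_z-u_{z-e_1})_{z\in B^\circ_\ell}$ has unit Jacobian. Hence \eqref{eq:U} gives $\Psi_\ell(y,\beta/2)\ge-C$.
Applying $U^\ell\ge c|F^\ell|^2-C$ to the other half of the exponent yields the lower bound.
The upper bound follows by restricting each $u_z$ to $[0,1]^m$.
Since $\Psi_\ell$ is concave in $\beta$, we have $[U^\ell]\le\frac2\beta(\Psi_\ell(y,\beta)-\Psi_\ell(y,\beta/2))$.
Finally, $|DU|^2\le CU$ bounds the derivative of $\Psi_\ell$ in a direction $y'$ by $C[U^\ell]^{1/2}|y'|_\ell$.

(ii) Suppose $|\nabla y|\le L$. In the integral defining $\Psi_n(y)$, restrict the skeleton variables to $[0,1]^m$.
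On each block they form a perturbation of seminorm at most $C\ell^{-1/2}$, and the integral over the interiors factorizes. By (i),
\begin{equation}\label{eq:tile}
\Psi_n(y)+C_1\le(1+C\ell^{-1/2})\,\lfloor n/\ell\rfloor^{-d}\sum_b\big(\Psi_\ell(\tau_by)+C_1\big)+C_L\frac\ell n ,
\end{equation}
where $C$ does not depend on $L$.
The choice $y=F$ gives $\limsup_n\Psi_n(F)\le\liminf_\ell\Psi_\ell(F)$. The convergence is locally uniform by (i).
Next take $y_x=Fx+n\varphi(x/n)$ with $\varphi\in C_c^\infty((0,1)^d)$. Then $\Psi_n(y)=\Psi_n(F)$ for large $n$.
Letting $n\to\infty$ and then $\ell\to\infty$ gives $\Psi(F)\le\int_{(0,1)^d}\Psi(F+\nabla\varphi)$.
Semiconcavity follows from \eqref{eq:jensen} with $\pm A$ and $\beta'=\beta$.

(iii) The periodic partition function equals $\int\exp(-\ell^d\Psi_\ell(F+\psi,\beta))\,d\psi$, where $\psi$ is $\ell$-periodic and vanishes on $B^\circ_\ell\cup\{0\}$.
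Restricting $\psi$ to values in $[0,1]^m$ bounds it below by $\exp(-\ell^d(\Psi(F,\beta)+o(1)))$.

For the converse, each $\psi$ is bounded, so $\Psi_n(F+\psi)-\Psi_n(F)\to0$ as $n\to\infty$ by (i).
Thus \eqref{eq:tile} gives $\Psi_\ell(F+\psi,\beta-\eps)\ge\Psi(F,\beta-\eps)-o(1)$, uniformly in $\psi$.
The remaining factor $\exp(-\eps\ell^dU^\ell)$ is at most $e^{C\eps\ell^d}$ times a Gaussian in the increments of $F+\psi$ along a spanning tree of the skeleton.
This Gaussian has integral $\exp(O_\eps(\ell^{d-1}))$. We conclude by letting $\ell\to\infty$ and then $\eps\to0$.
\end{proof}

The lemma implies that for $|F^\ell|+|A|\le M$ and $D^\ell\le1$,
\begin{equation}\label{eq:affine}
|\Psi_\ell(y+A,\beta)-\Psi(F^\ell+A,\beta)|\le C_MD^\ell+\eps_{M,\ell},\qquad\lim_{\ell\to\infty}\eps_{M,\ell}=0 .
\end{equation}

From now on configurations are taken modulo constants, unless stated otherwise.
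A \emph{test function} is a bounded $C^1$ function of finitely many differences $y_x-y_z$, with bounded derivatives.

\begin{definition}
A law of $y$ is \emph{stationary} if it is shift invariant and $\E|\nabla y_0|^2<\infty$. It is \emph{$\beta$-Gibbs} if
\begin{equation}\label{eq:gibbs}
\E\big(\partial_{y_x}g+\beta gf_x\big)=0\qquad\text{for all $x$ and all test functions }g .
\end{equation}
\end{definition}

For a stationary law, the ergodic theorem gives random limits $F,\sigma,\mathsf u$ of $F^\ell,s^\ell,U^\ell$.
The convergence is almost sure and in $L^1$, and for the first two also in $L^2$.
The next lemma is a form of the Gibbs variational principle; compare \cite{She,KL}. For convex potentials its identities are in \cite{FS}. We set
\[
\varpi_x=\sum_a\partial_aU_x\cdot(y_{x+a}-y_x).
\]

\begin{lemma}\label{lem:gibbs}
For every stationary law, $D^\ell\to0$ in $L^2$. If the law is also $\beta$-Gibbs, then almost surely
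\begin{equation}\label{eq:super}
\Psi(F+A,\beta')\le\Psi(F,\beta)+(\beta'-\beta)\mathsf u+\beta'\sigma:A+C\beta'|A|^2\qquad\text{for all }A,\beta'.
\end{equation}
In particular $\beta\sigma=\Psi_F(F,\beta)$ and $\mathsf u=\Psi_\beta(F,\beta)$ whenever the respective derivative exists. Moreover,
\begin{equation}\label{eq:virial}
\E\varpi_0=\frac m\beta+\E(F:\sigma).
\end{equation}
\end{lemma}

\begin{proof}
For fixed $k$ the field $\omega=y-y^k$ is stationary and square integrable, and $\nabla\omega_x=\nabla y_x-F^k_x$.
Take $u=-\omega1_{B^\circ_\ell}$ in the definition of $D^\ell$. The gradient of $y+u$ equals $F^k_x$ except on $O(\ell^{d-1})$ bonds of $B_{\ell+r}$. Therefore
\[
\E(D^\ell)^2\le C\E|F^k-F|^2+C\E|F^\ell-F|^2+C_k/\ell ,
\]
and the first claim follows.

Suppose \eqref{eq:gibbs} holds. Normalize $y_0=0$ and let $\mathcal G_\ell$ be generated by the $y_x$ with $x\notin B^\circ_\ell$.
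Use \eqref{eq:gibbs} with $x\in B^\circ_\ell$ and $g=g_1\exp(\beta\ell^dU^\ell)$, where $g_1$ has compact support in finitely many variables that include those of $B_{\ell+r}$.
It shows that $\exp(\beta\ell^dU^\ell)$ times the conditional law of $y|_{B^\circ_\ell}$ given $\mathcal G_\ell$ has zero distributional gradient.
Hence $[\,\cdot\,]=\E(\,\cdot\,|\mathcal G_\ell)$.

The limits $\sigma,\mathsf u$ do not change when finitely many atoms are moved, so they are $\mathcal G_\ell$-measurable.
Consequently $[s^\ell]\to\sigma$ and $[U^\ell]\to\mathsf u$ in $L^1$.
By \eqref{eq:affine} we may pass to the limit in probability in \eqref{eq:jensen}.
This gives \eqref{eq:super} for rational $(A,\beta')$, and then for all by continuity.

For \eqref{eq:virial} write
\[
\varpi_0=\sum_a\partial_aU_0\cdot\omega_a+\sum_a\partial_aU_0\cdot(y^k_a-y^k_0).
\]
By shift invariance the first sum has mean $-\E(f_0\cdot\omega_0)$. This equals $m(1-k^{-d})/\beta$ by \eqref{eq:gibbs}, which extends to linear $g$ by truncation.
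As $k\to\infty$ we have $y_a^k-y_0^k\to Fa$ in $L^2$. So the mean of the second sum tends to $\E(F:s_0)=\E(F:\sigma)$.
\end{proof}

\section{Relative Energy}\label{sec:rel}
Fix a matrix $F_0$ and consider states for which $y-F_0$ and $p$ are $N$-periodic.
We write $\langle\,\cdot\,\rangle$ for the average over $x\in(\Z/N\Z)^d$.
Let $\mu_t^N$ be the law at time $Nt$ of the process \eqref{eq:newton}, \eqref{eq:coll}, with collision rate satisfying
\begin{equation}\label{eq:gamma}
\gamma_N\le1,\qquad N\gamma_N\to\infty .
\end{equation}
The generator is $N(\mathcal A+\gamma_N\sum_{xz}(P_{xz}-1))$, where $\mathcal A$ is the Liouville operator and $P_{xz}$ averages over \eqref{eq:coll}.
If a law $\mu$ has Lebesgue density $\rho$ in the variables $(y_x-y_0)_{x\ne0}$ and $p$, its entropy is $S(\mu)=-\int\rho\log\rho$.
We work under the assumption
\begin{itemize}
\item[\textbf{(H)}] There is $K_0$ such that $\E\langle\mathsf e\rangle\le K_0$ at $t=0$ and $S(\mu_0^N)\ge-K_0N^d$ for all $N$.
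\end{itemize}

Energy is conserved, so $\E\langle|p|^2+|\nabla y|^2\rangle\le C$ at all times.
The probability measure $\pi\propto\exp(-\sum\mathsf e_x)$ is preserved by the Hamiltonian flow, and each $P_{xz}$ is a conditional expectation for $\pi$.
By \textbf{(H)}, the relative entropy $H(\mu_0^N|\pi)$ is at most $CN^d$.
For a density $g$ and $P=P_{xz}$, Jensen's inequality gives $\int(Pg-g)\log g\,d\pi\le-\int g\log(g/Pg)\,d\pi$.
The usual entropy balance and Pinsker's inequality therefore show that $S(\mu^N_t)$ is nondecreasing and that
\begin{equation}\label{eq:prod}
N^{-d}\sum_{xz}\int_0^\infty\|\mu_t^N-\mu_t^NP_{xz}\|_{TV}^2\,dt\le\frac C{N\gamma_N}.
\end{equation}

\begin{definition}[Stable set]
An open set $\cO\subset\R^{m\times d}\times(0,\infty)$ is \emph{stable} if $\Psi\in C^3(\cO)$ and
\begin{equation}\label{eq:sqc}
\int_{\R^d}\big(\Psi(F+\nabla\varphi,\beta)-\Psi(F,\beta)\big)\,d\xi\ge c_0\int_{\R^d}|\nabla\varphi|^2\,d\xi
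\end{equation}
for all $(F,\beta)\in\cO$ and $\varphi\in C_c^\infty(\R^d,\R^m)$, with $c_0>0$ uniform on compact subsets of $\cO$.
\end{definition}

By Lemma \ref{lem:free}, inequality \eqref{eq:sqc} always holds with $c_0=0$.

\begin{definition}[Strong solution]
A \emph{strong solution} on $[0,T]$ is a pair $\bar y\in C^3$, $\bb\in C^2$ of functions of $(t,\xi)\in[0,T]\times\R^d$ with the following properties.
The functions $\bar y-F_0\xi$ and $\bb$ are $\Z^d$-periodic.
With $\bar F=\nabla\bar y$ and $\bar v=\partial_t\bar y$, the pair $(\bar F,\bb)$ takes values in a stable set $\cO$, and $(\bar F,\bar v,\bb)$ solves \eqref{eq:TE}.
\end{definition}

A bar denotes evaluation on the strong solution, at $\xi=x/N$ inside lattice averages. The relative energy, weighted by the inverse temperature, is
\begin{equation}\label{eq:relen}
\cE_N(t)=\E\av{\bb\big(\tfrac12|p-\bar v|^2+U-\bar\Sigma:(\nabla y-\bar F)\big)-\bar\Phi}-N^{-d}S(\mu^N_t).
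\end{equation}
We collect the conserved quantities, their fluxes, and the equilibrium values of both as functions of $(F,v,\beta)$:
\begin{align*}
w&=(\nabla y,\,p,\,\mathsf e),&J_j&=(p\otimes e_j,\,se_j,\,q\cdot e_j),\\
\hat w&=(F,\,v,\,\tfrac12|v|^2+\Phi_\beta),&\hat J_j&=(v\otimes e_j,\,\Sigma e_j,\,v\cdot\Sigma e_j).
\end{align*}
Let $\bar w,\bar J$ be the values of $\hat w,\hat J$ on the strong solution. Put $\bar\Lambda=(-\bb\bar\Sigma,-\bb\bar v,\bb)$ and
\[
\Xi(w,J)=\partial_t\bar\Lambda\cdot(w-\bar w)-\sum_j\partial_j\bar\Lambda\cdot(J_j-\bar J_j).
\]
The following computation is the standard one of the relative entropy method and uses no convexity.

\begin{lemma}\label{lem:rel}
Under \textbf{(H)}, for $t\le T$ and $r<\ell\le N$,
\begin{equation}\label{eq:relineq}
\cE_N(t)\le\cE_N(0)+\int_0^t\E\av{\Xi(w^\ell,J^\ell)}\,dt'+C\frac\ell N .
\end{equation}
For $(F,v,\beta)$ within a fixed small distance of $(\bar F,\bar v,\bb)$,
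\begin{equation}\label{eq:quad}
|\Xi(\hat w,\hat J)|\le C\big(|F-\bar F|^2+|v-\bar v|^2+|\beta-\bb|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
The quantity averaged in \eqref{eq:relen} equals $\bar\Lambda\cdot(w-\bar w)+\bar\eta$, where $\eta=\beta\Phi_\beta-\Phi$ is the thermodynamic entropy.
System \eqref{eq:TE} gives $\partial_t\bar\Phi_\beta=\bar\Sigma:\partial_t\bar F$, and hence $\partial_t\bar\eta=0$.
For a periodic scalar field $g$,
\begin{align*}
\mathcal A\sum_xg_xp_x&=-\sum_{x,a}(g_{x+a}-g_x)\,\partial_aU_x,\\
\mathcal A\sum_xg_x\mathsf e_x&=-\sum_{x,a}(g_{x+a}-g_x)\,\partial_aU_x\cdot p_{x+a},
\end{align*}
and $\mathcal A\nabla y=\nabla p$. The operator $\sum(P_{xz}-1)$ acts on $p$ and on $|p|^2$ as half the lattice Laplacian. Summation by parts gives
\[
\frac d{dt}\E\av{\bar\Lambda\cdot w}=\E\av{\partial_t\bar\Lambda\cdot w-\textstyle\sum_j\partial_j\bar\Lambda\cdot J_j}+O(1/N).
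\]
By \eqref{eq:TE} the same identity holds for $\bar w,\bar J$. We subtract the two and use that the entropy does not decrease.
Replacing $w,J$ by block averages costs $O(\ell/N)$, which proves \eqref{eq:relineq}.

Since $\hat w,\hat J$ are $C^2$, for \eqref{eq:quad} it suffices that the first variation of $\Xi(\hat w,\hat J)$ vanishes at the strong solution.
Dropping the bars, the coefficient of $\delta v$ is
\[
-\partial_t(\beta v)+v\,\partial_t\beta+\div(\beta\Sigma)-\Sigma\nabla\beta=0 .
\]
The remaining terms are $-\partial_t\Phi_F:\delta F+\partial_t\beta\,\delta\Phi_\beta+\beta\nabla v:\delta\Sigma$.
We insert $\nabla v=\partial_tF$, $\beta\,\delta\Sigma=\delta\Phi_F-\Sigma\,\delta\beta$ and $\Sigma:\partial_tF=\partial_t\Phi_\beta$. This gives
\[
\big(\partial_tF:\delta\Phi_F+\partial_t\beta\,\delta\Phi_\beta\big)-\big(\partial_t\Phi_F:\delta F+\partial_t\Phi_\beta\,\delta\beta\big),
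\]
which vanishes because $D^2\Phi$ is symmetric.
\end{proof}

\section{The thermoelastic limit for non-convex energies}\label{sec:main}
Throughout this section we assume \eqref{eq:gamma} and \textbf{(H)} and fix a strong solution.
The elastic part of $\cE_N$ corresponds to
\[
G(t,\xi,A)=\Psi(\bar F+A,\bb)-\bar\Psi-\bar\Psi_F:A ,
\]
which may be negative. Following the idea of \cite{GT}, we add a multiple of $\E\langle|\zeta|^2\rangle$ to $\cE_N$, where
\[
\zeta_x=\frac{y_x}N-\bar y\Big(t,\frac xN\Big)-\av{y/N-\bar y}.
\]
Define the block velocity and the block temperature by
\[
v^\ell=p^\ell,\qquad \theta^\ell=\tfrac1m\big((|p|^2)^\ell-|v^\ell|^2\big).
\]
The kinematic equation gives $\frac d{dt}\langle|\zeta|^2\rangle=2\langle\zeta\cdot(p-\bar v)\rangle$.
Since $\E\langle|\nabla\zeta|^2\rangle\le CN^{-2}$, we may replace $p$ by $v^\ell$ and obtain
\begin{equation}\label{eq:kin}
\frac d{dt}\E\av{|\zeta|^2}\le\E\av{|\zeta|^2+|v^\ell-\bar v|^2}+C\frac\ell N .
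\end{equation}

The correction restores coercivity through a G{\aa}rding inequality of the type proved in \cite{KS}.
We need a truncated version, because \eqref{eq:affine} is not uniform for large strains.

\begin{lemma}\label{lem:garding}
There are $c_2,\lambda_0>0$ and numbers $\eps_M\to0$ as $M\to\infty$ such that $\tilde G=G-c_2|A|^2$ satisfies, for large $M$, all $t\le T$ and all $\varphi\in H^1(\T^d,\R^m)$,
\[
\int_{\T^d}\min\{\tilde G(t,\xi,\nabla\varphi),M\}\,d\xi\ge-\lambda_0\|\varphi\|_2^2-\eps_M\|\nabla\varphi\|_2^2 .
\]
\end{lemma}

\begin{proof}
We suppress $t$. We have $G(\xi,0)=0$, $G\ge c|A|^2-C$, and
\begin{equation}\label{eq:Gprop}
\begin{split}
|G(\xi,A)-G(\xi,A')|&\le C(|A|+|A'|)|A-A'|,\\
|G(\xi,A)-G(\xi',A)|&\le C|\xi-\xi'||A|^2 .
\end{split}
\end{equation}
For small matrices \eqref{eq:Gprop} follows from $\Psi\in C^3(\cO)$, and otherwise from Lemma \ref{lem:free}(i).

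Divide $\T^d$ into cubes of side $h$ with centres $\xi_i$.
Let $\chi_i$ be a cutoff supported in the $i$-th cube and equal to one outside a boundary layer of width $\kappa h$.
After a translation of the grid, the union $\mathcal L$ of the layers satisfies $\int_{\mathcal L}|\nabla\varphi|^2\le2d\kappa\|\nabla\varphi\|_2^2$.
By \eqref{eq:Gprop} and \eqref{eq:sqc},
\begin{align*}
\int G(\xi,\nabla\varphi)&\ge\sum_i\int G(\xi_i,\nabla(\chi_i\varphi))-Ch\|\nabla\varphi\|_2^2-C\int_{\mathcal L}\Big(|\nabla\varphi|^2+\frac{|\varphi|^2}{\kappa^2h^2}\Big)\\
&\ge(c_0-Ch-C\kappa)\|\nabla\varphi\|_2^2-C(\kappa h)^{-2}\|\varphi\|_2^2 .
\end{align*}
Fixing $h,\kappa,c_2$ small and writing $(\varphi)$ for the mean of $\varphi$, we get
\begin{equation}\label{eq:gard}
\tilde G\ge-C,\qquad\int\tilde G(\xi,\nabla\varphi)\ge-C\|\varphi-(\varphi)\|_2^2 .
\end{equation}

Next we use Lipschitz truncation \cite{AF}. Let $E_L$ be the set where the maximal function of $|\nabla\varphi|$ exceeds $L$.
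There is a $CL$-Lipschitz map $\varphi_L$ with $\nabla\varphi_L=\nabla\varphi$ almost everywhere outside $E_L$.
The maximal theorem gives $\sum_k4^k|E_{2^k}|\le C\|\nabla\varphi\|_2^2$.
So for each $n$ there is $L\in\{2,4,\dots,2^n\}$ with $L^2|E_L|\le C\|\nabla\varphi\|_2^2/n$.
If $M\ge C4^n$, then $\tilde G(\xi,\nabla\varphi_L)\le M$, and \eqref{eq:gard} yields
\[
\int\min\{\tilde G(\xi,\nabla\varphi),M\}\ge\int\tilde G(\xi,\nabla\varphi_L)-CL^2|E_L|\ge-C\|\varphi_L-(\varphi_L)\|_2^2-\frac Cn\|\nabla\varphi\|_2^2 .
\]
If $|E_L|\le n^{-1/2}$, the Sobolev--Poincar\'e inequality with exponent $2d/(d+2)$ and H\"older's inequality give
\[
\|\varphi-\varphi_L-(\varphi-\varphi_L)\|_2^2\le C|E_L|^{2/d}\|\nabla(\varphi-\varphi_L)\|_2^2\le Cn^{-1/d}\|\nabla\varphi\|_2^2 ,
\]
the bracket on the left again denoting the mean.
If $|E_L|>n^{-1/2}$, then $\|\varphi_L-(\varphi_L)\|_2^2\le CL^2\le Cn^{-1/2}\|\nabla\varphi\|_2^2$.
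In both cases $\|\varphi_L-(\varphi_L)\|_2^2\le2\|\varphi\|_2^2+Cn^{-1/d}\|\nabla\varphi\|_2^2$, and the lemma follows.
\end{proof}

We turn to local equilibrium. Let $\bar\mu^N$ be the average of $\mu^N_t$ over $t\in[0,T]$ and over all shifts, viewed as a law on configurations in $\Z^d$.
These laws are tight by the energy bound.
\emph{We fix a subsequence along which $\bar\mu^N$ converges weakly}, and call the limit $\bar\mu$. It is shift invariant and has finite second moments.
Let $\mathcal C\subset\cO$ be a compact neighbourhood of the range of $(\bar F,\bb)$. If $(F^\ell,1/\theta^\ell)\in\mathcal C$, put
\[
\Delta^\ell=|(w^\ell,J^\ell)-(\hat w,\hat J)(F^\ell,v^\ell,1/\theta^\ell)| .
\]
Otherwise put $\Delta^\ell=0$. The derivation of the Gibbs property in the next proof follows the idea of \cite{OVY,FFL}.

\begin{lemma}\label{lem:oneblock}
Along the chosen subsequence,
\[
\lim_{\ell\to\infty}\limsup_{N\to\infty}\int_0^T\E\av{\min\{1,D^\ell+\Delta^\ell\}}\,dt=0 .
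\]
\end{lemma}

\begin{proof}
The function $\min\{1,D^\ell+\Delta^\ell\}$ is local and upper semicontinuous.
So it suffices to show that $D^\ell+\Delta^\ell\to0$ in probability under $\bar\mu$. For $D^\ell$ this is Lemma \ref{lem:gibbs}.
In this proof $\E$ refers to $\bar\mu$.

By \eqref{eq:prod}, $\bar\mu$ is invariant under each $P_{xz}$, and hence under \eqref{eq:coll} for each fixed $O$.
The choice $O=-I$ exchanges two neighbouring momenta and leaves $y$ fixed.
By de Finetti's theorem, given $y$ and the limiting empirical law $\nu$ of the momenta, the $p_x$ are independent with law $\nu$.
Collisions do not change $(y,\nu)$. Thus the conditional covariance of $p_x-p_z$ is $O(m)$-invariant, and $\nu$ has covariance $\theta I$ for some $\theta\ge0$.
Let $v$ be the mean of $\nu$. Then $v^\ell\to v$ and $\theta^\ell\to\theta$.

Because $\sum_a\partial_aU_x=0$, the average $f^\ell$ reduces to boundary terms, and $\E|f^\ell|^2\le C\ell^{-2}$.
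Computing conditional variances given $(y,\nu)$ and using the Cauchy--Schwarz inequality, we also find
\begin{equation}\label{eq:lln}
\E\big|((p-v)\cdot f)^\ell\big|+\E\big|q^\ell-(s^\ell)^Tv\big|\le C\ell^{-d/2}.
\end{equation}
Consequently $\mathcal Av^\ell=f^\ell$ and $\mathcal A\theta^\ell=\frac2m((p\cdot f)^\ell-v^\ell\cdot f^\ell)$ tend to zero in $L^1$.

Let $g$ be a test function, $\psi\in C_c^\infty$, and $X=g(y)\psi(p_x,v^\ell,\theta^\ell)$.
Since $X$ is bounded, the $\bar\mu^N$-mean of $\mathcal AX+\gamma_N\sum(P_{zz'}-1)X$ is $O(1/N)$.
The mean of the collision term tends to zero by \eqref{eq:prod}.
The function $\mathcal AX$ is continuous and grows at most linearly, so it is uniformly integrable. Hence $\E\mathcal AX=0$.
Letting $\ell\to\infty$ and using $\sum_z\partial_{y_z}g=0$ gives
\[
\E\Big(\psi(p_x,v,\theta)\sum_z(p_z-v)\cdot\partial_{y_z}g+g\,f_x\cdot\partial_p\psi(p_x,v,\theta)\Big)=0 .
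\]
By dominated convergence we may take for $\psi$ any component of $(p_x-v)h(\theta)$, with $h\in C_c^\infty(\R)$.
Conditioning on $(y,\nu)$ then yields
\[
\E\big(h(\theta)(\theta\,\partial_{y_x}g+gf_x)\big)=0 .
\]
The variable $\theta$ is shift invariant. So for almost every value $\theta>0$, the conditional law of $y$ given $\theta$ is stationary and $(1/\theta)$-Gibbs.

On the event $(F,1/\theta)\in\mathcal C$, Lemma \ref{lem:gibbs} and \eqref{eq:lln} show that $\Delta^\ell\to0$ in probability.
On its complement, which includes $\theta=0$, we have $\Delta^\ell=0$ for large $\ell$ because $\mathcal C$ is compact.
\end{proof}

We write $\negl$ for any nonnegative function of $(t,N,\ell,M)$ such that, along the subsequence,
\[
\lim_{M\to\infty}\limsup_{\ell\to\infty}\limsup_{N\to\infty}\int_0^T\negl\,dt=0 .
\]
With $\bar\theta=1/\bb$ and a threshold $K\ge1$, we measure the distance of a block from the strong solution by
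\begin{align*}
Q&=|v^\ell-\bar v|^2+\min\{|\theta^\ell-\bar\theta|,|\theta^\ell-\bar\theta|^2\},\\
Z&=Q+|F^\ell-\bar F|^2+U^\ell1_{\{U^\ell>K\}} .
\end{align*}

\begin{lemma}\label{lem:coercive}
There are $K,\alpha,\lambda>0$, depending only on $U$ and the strong solution, such that
\[
\alpha\,\E\av{Z+|\zeta|^2}\le\cE_N(t)+\lambda\,\E\av{|\zeta|^2}+\negl .
\]
\end{lemma}

\begin{proof}
We first bound the entropy. On the block $x+B_\ell$ freeze all barred quantities at $x/N$.
Take $C_1$ from Lemma \ref{lem:free}, for an interval containing all values of $\bb$ and $\bb/2$. Set
\begin{align*}
k_x&=\frac{\bb}{2\ell^d}\sum_{z\in B_\ell}|p_{x+z}-\bar v|^2-\frac m2\log\frac\bb{2\pi},\\
\Gamma_x&=\max\Big\{\Psi_\ell(\tau_xy,\bb),\ \frac\bb2U_x^\ell-C_1\Big\},\qquad I_x=k_x-\alpha_1Q_x+\bb U^\ell_x-\Gamma_x .
\end{align*}
The function $\exp(-\ell^dk_x)$ is a Gaussian probability density for the momenta of the block.
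Under it, $\ell^dQ_x$ has exponential tails uniformly in $\ell$, by Bernstein's inequality for chi-square variables.
The integral of $\exp(-\ell^d(\bb U_x^\ell-\Gamma_x))$ over the interior positions is at most $2$, since each entry of the maximum contributes at most $1$.
So for small $\alpha_1>0$, the integral of $\exp(-\ell^dI_x)$ over the momenta and interior positions of the block is at most $C$, whatever the other variables are.

Let $N\ge\ell^2$ and pack blocks into the torus.
Consider the increments of $y$ along a spanning tree of the skeleton, together with the momenta outside all blocks.
These are $O(N^d/\ell)$ variables whose second moments sum to $O(N^d)$. By comparison with a Gaussian, their entropy is at most $CN^d\ell^{-1}\log\ell$.
Given them, the entropy of the variables of block $b$ is at most $\ell^d\,\E I_b+C$, by Gibbs' inequality.
We use subadditivity of entropy and average over all translations of the packing. As $\E\langle|I|\rangle\le C$, this gives
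\[
N^{-d}S(\mu_t^N)\le\E\langle I\rangle+C\ell^{-1}\log\ell .
\]
Freezing the coefficients in \eqref{eq:relen} costs $O(\ell/N)$. With $A=F^\ell-\bar F$ we obtain
\begin{equation}\label{eq:step1}
\cE_N\ge\E\av{\alpha_1Q+\Gamma'}-\negl,\qquad\Gamma':=\Gamma-\bar\Psi-\bar\Psi_F:A .
\end{equation}

Next we bound $\Gamma'$ pointwise. Since $|A|^2\le C(1+U^\ell)$, the second entry of $\Gamma$ gives
\begin{equation}\label{eq:crude}
\Gamma'\ge c_1U^\ell-C_2 .
\end{equation}
Let $K=\max\{1,2C_2/c_1\}$. We claim that for some $\alpha_2>0$ independent of $M$,
\begin{equation}\label{eq:point}
\Gamma'\ge\min\{\tilde G(A),M\}+\alpha_2\big(|A|^2+U^\ell1_{\{U^\ell>K\}}\big)-\varrho,
\end{equation}
where $\varrho=C_M\min\{1,D^\ell\}+\eps'_{M,\ell}$ and $\eps'_{M,\ell}\to0$ as $\ell\to\infty$.

For small $\alpha_2$, this follows from \eqref{eq:crude} when $U^\ell$ exceeds a constant $K_M$.
Suppose $U^\ell\le K_M$. Then $|F^\ell|\le C_M$, and we have $\Gamma'\ge G(A)-\varrho$: use \eqref{eq:affine} if $D^\ell\le1$, and \eqref{eq:crude} if $D^\ell>1$.
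This proves \eqref{eq:point} when $U^\ell\le K$, provided $\alpha_2\le c_2$.
When $U^\ell>K$ we also have $\Gamma'\ge c_1U^\ell/2$. Since $G\le C_3|A|^2$ with $C_3\ge c_2$, the convex combination with weight $a=c_2/(2C_3)$ gives
\[
\Gamma'\ge G(A)-\frac{c_2}2|A|^2+\frac{ac_1}2U^\ell-\varrho .
\]
This proves the claim. By Lemma \ref{lem:oneblock}, $\E\langle\varrho\rangle=\negl$.

Finally, let $\varphi$ be the multilinear interpolation on $\T^d$ of the values $\varphi(x/N)=\zeta_x^\ell$. Then $\|\varphi\|_2^2\le\langle|\zeta|^2\rangle$. We have
\[
N\nabla\zeta^\ell_x=A_x+O(\ell/N),\qquad\av{|F^\ell_{x+e_j}-F_x^\ell|^2}\le4\ell^{-2}\av{|\nabla y|^2}.
\]
So $\nabla\varphi$ differs from the step function with values $A_x$ by $O(1/\ell)$ in $L^2$ of space and probability.
By \eqref{eq:Gprop} and Lemma \ref{lem:garding},
\[
\E\av{\min\{\tilde G(A),M\}}\ge-\lambda_0\E\av{|\zeta|^2}-C\eps_M-C/\ell .
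\]
Together with \eqref{eq:step1} and \eqref{eq:point}, this proves the lemma with $\lambda=\lambda_0+1$.
\end{proof}

We can now prove the stability estimate and the hydrodynamic limit.

\begin{theorem}\label{thm:main}
Let $d\ge2$, let $U$ satisfy \eqref{eq:U}, and assume \eqref{eq:gamma} and \textbf{(H)}.
Let $(\bar y,\bb)$ be a strong solution of \eqref{eq:TE} on $[0,T]$, and set
\[
\delta_0=\limsup_{N\to\infty}\Big(\max\{\cE_N(0),0\}+\E\av{|\zeta(0)|^2}\Big).
\]
Then, with $C$ depending only on $U$, $T$ and the strong solution,
\begin{equation}\label{eq:stab}
\limsup_{N\to\infty}\ \sup_{t\le T}\ \E\av{|\zeta(t)|^2}\le C\delta_0 .
\end{equation}
If $\delta_0=0$, then strain, momentum and energy converge: for every $g\in C(\T^d)$,
\begin{equation}\label{eq:limit}
\lim_{N\to\infty}\sup_{t\le T}\E\bigg|\frac1{N^d}\sum_xg\Big(\frac xN\Big)(\nabla y_x,p_x,\mathsf e_x)-\int_{\T^d}g\,\big(\bar F,\bar v,\tfrac12|\bar v|^2+\bar\Phi_\beta\big)\,d\xi\bigg|=0 .
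\end{equation}
\end{theorem}

\begin{proof}
Every subsequence has a further subsequence along which $\bar\mu^N$ converges. So it suffices to argue along the one fixed above.

From $|DU|^2\le CU$ we get $|w^\ell|+|J^\ell|\le C(1+\mathsf e^\ell+\mathsf b)$, where
\[
\mathsf b_x=\ell^{-d}\sum_{z\in B_{\ell+r}\setminus B_\ell}|p_{x+z}|^2,\qquad\E\langle\mathsf b\rangle\le C/\ell .
\]
Fix a small $z_0\in(0,1)$. If $Z\ge z_0$, then $1+\mathsf e^\ell\le CZ$, because $\mathsf e^\ell=U^\ell+\frac12|v^\ell|^2+\frac m2\theta^\ell$.
If $Z<z_0$, then $\mathsf e^\ell\le C$, the point $(F^\ell,1/\theta^\ell)$ lies in $\mathcal C$, and \eqref{eq:quad} applies to $(F^\ell,v^\ell,1/\theta^\ell)$.
In both cases,
\begin{align}
|\Xi(w^\ell,J^\ell)|&\le C\big(Z+\min\{1,\Delta^\ell\}+\mathsf b\big),\label{eq:flux}\\
|w^\ell-\bar w|&\le C\big(Z+\sqrt Z+\min\{1,\Delta^\ell\}+\mathsf b\big).\label{eq:wdist}
\end{align}

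Let $Y(t)=\E\langle Z+|\zeta|^2\rangle$. We add $\lambda$ times the integral of \eqref{eq:kin} to \eqref{eq:relineq}.
The left side is bounded below by Lemma \ref{lem:coercive}. The right side is bounded above by \eqref{eq:flux} and Lemma \ref{lem:oneblock}. Thus
\[
Y(t)\le C\delta_0+C\int_0^tY\,dt'+\negl .
\]
Since $Y$ does not depend on $M$, Gronwall's lemma for $\int_0^tY$ gives
\begin{equation}\label{eq:Y}
\limsup_{\ell\to\infty}\limsup_{N\to\infty}\int_0^TY\,dt\le C\delta_0 .
\end{equation}
Inserting this in \eqref{eq:kin} proves \eqref{eq:stab}.

Now let $\delta_0=0$. By density we may assume that $g$ is smooth.
By \eqref{eq:wdist}, \eqref{eq:Y} and Lemma \ref{lem:oneblock}, the expectation in \eqref{eq:limit} tends to zero in $L^1(0,T)$.
It is also Lipschitz in $t$, uniformly in $N$.
Indeed, between collisions $|\frac d{dt}\langle gw\rangle|\le C(1+\langle\mathsf e\rangle)$.
A collision of $x,z$ changes $\langle gw\rangle$ by at most $CN^{-d-1}(1+\mathsf e_x+\mathsf e_z)$, and it occurs at rate $N\gamma_N\le N$.
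Hence the convergence is uniform in $t$.
\end{proof}

\begin{remark}[Initial data]\label{rem:data}
The condition $\delta_0=0$ holds if at $t=0$ we have $\E\langle|\zeta|^2\rangle\to0$, the limit \eqref{eq:limit}, and $N^{-d}S(\mu_0^N)\to\int\bar\eta\,d\xi$.
In words, the data have the right profile and the corresponding thermodynamic entropy.

Every strong solution admits data with \textbf{(H)} and $\delta_0=0$. Pack blocks of side $\ell=\lfloor\sqrt N\rfloor$ into the torus.
Put $y_0=N\bar y(0,0)$, and choose the other skeleton positions independently and uniformly in $N\bar y(0,x/N)+[0,1]^m$.
Fill block $b$ according to the normalized integrand of \eqref{eq:Psil} with $\beta=\bb(0,b/N)$.
Take independent Gaussian momenta with mean $\bar v$ and covariance $\bar\theta I$.
Lemma \ref{lem:free}(i) gives \textbf{(H)}, and Poincar\'e's inequality on the blocks gives $\E\langle|\zeta|^2\rangle\le C\ell^2/N^2$.
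The skeleton has entropy zero, and the positions in block $b$ have conditional entropy $\ell^d\,\E(\beta U^\ell_b-\Psi_\ell(\tau_by,\beta))$.
So $\cE_N(0)\to0$ by \eqref{eq:affine}.
\end{remark}

\section{From the interface model to nonlinear diffusion}\label{sec:grad}
In this section $m=1$ and $\beta>0$ is fixed. We consider $N$-periodic heights, no longer taken modulo constants, which solve
\begin{equation}\label{eq:langevin}
dy_x=N^2f_x\,dt+N\sqrt{2/\beta}\,dB_x
\end{equation}
with independent Brownian motions $B_x$. Let $h^N(t)$ be the step function on $\T^d$ with value $y_x/N$ on the cell at $x/N$.
The surface tension is $W=\Psi(\cdot,\beta)/\beta$.
For $m=1$ quasiconvexity is convexity, so by Lemma \ref{lem:free} the function $W$ is convex, semiconcave and coercive.
In particular it is differentiable and $DW$ is Lipschitz.
By the theory of convex gradient flows, for $h_0\in H^1(\T^d)$ the problem
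\begin{equation}\label{eq:pde}
\partial_th=\div DW(\nabla h),\qquad h(0)=h_0,
\end{equation}
has a unique weak solution in $C([0,\infty);L^2)\cap L^\infty(0,\infty;H^1)$.

We place one more assumption, which only concerns large gradients:
\begin{equation}\label{eq:V}\tag{V}
\varpi_0\ge-C .
\end{equation}

\begin{remark}[Potentials]
For $U_0=\sum_jV(y_{e_j}-y_0)$ with $V\ge0$, conditions \eqref{eq:U} and \eqref{eq:V} hold if $V\in C^2$, $|V''|\le C$, $V(a)\ge ca^2-C$ and $aV'(a)\ge-C$.
This allows any number of wells of any depth. It also covers the potentials of \cite{BK}, for which distinct ergodic Gibbs measures have the same slope.
\end{remark}

The proof combines Lemma \ref{lem:gibbs} with the $L^2$ method of \cite{FS}. As $W$ is convex, no correction is needed here.

\begin{theorem}\label{thm:grad}
Let $d\ge2$, $m=1$ and $\beta>0$, and let $U$ satisfy \eqref{eq:U} and \eqref{eq:V}.
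Assume \textbf{(H)}, with the momenta omitted, and $\E\|h^N(0)-h_0\|_2^2\to0$ for some $h_0\in H^1(\T^d)$.
Then for every $t>0$ the solution $h$ of \eqref{eq:pde} satisfies
\[
\lim_{N\to\infty}\E\|h^N(t)-h(t)\|_2^2=0 .
\]
\end{theorem}

\begin{proof}
Let $\pi\propto\exp(-\beta\sum U_x)$ be the equilibrium law of $y$ modulo constants, and let $\rho_t$ be the density at time $t$ with respect to $\pi$.
The entropy dissipation inequality and \textbf{(H)} give
\[
\int\rho_t\log\rho_t\,d\pi+\frac{N^2}\beta\int_0^t\sum_x\E|\partial_{y_x}\log\rho_{t'}|^2\,dt'\le CN^d .
\]
Since $\int\exp(\frac\beta2\sum U_x)\,d\pi\le e^{CN^d}$, the first term yields $\E\langle U\rangle\le C$.

Fix $t$, define $\bar\mu^N$ by averaging over $[0,t]$ and over shifts, and pass to a subsequence with limit $\bar\mu$.
For a test function $g$ we have $\E(\partial_{y_x}g+\beta gf_x)=-\E(g\,\partial_{y_x}\log\rho)$ at each time.
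So the $\bar\mu^N$-mean of $\partial_{y_x}g+\beta gf_x$ is $O(1/N)$, and $\bar\mu$ is stationary and $\beta$-Gibbs.
Lemma \ref{lem:gibbs} gives $\sigma=DW(F)$ almost surely. Functions of linear growth are uniformly integrable, hence
\begin{equation}\label{eq:ob1}
\lim_{\ell\to\infty}\lim_{N\to\infty}\int_0^t\E\av{|s^\ell-DW(F^\ell)|}\,dt'=0 .
\end{equation}
The function $j_M(F)=\min\{F\cdot DW(F),M\}$ is continuous. It is bounded because $F\cdot DW(F)\ge W(F)-W(0)$.
By \eqref{eq:V}, Fatou's lemma and \eqref{eq:virial},
\begin{equation}\label{eq:ob2}
\liminf_{N\to\infty}\int_0^t\E\av{\varpi-\tfrac1\beta}\,dt'\ge\lim_{\ell\to\infty}\lim_{N\to\infty}\int_0^t\E\av{j_M(F^\ell)}\,dt' .
\end{equation}

Let $\varphi$ and $\mathsf J$ be the spatial mollifications at scale $\eps$ of $h$ and $DW(\nabla h)$, so that $\partial_t\varphi=\div\mathsf J$.
Put $\zeta_x=y_x/N-\varphi(t,x/N)$.
Then $\E\langle\zeta^2\rangle$ is bounded on $[0,t]$, by Poincar\'e's inequality and because $\langle y\rangle/N$ is a Brownian motion with variance $O(N^{-d})$.
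It\^o's formula and summation by parts give
\[
\frac12\frac d{dt}\E\av{\zeta^2}=\E\av{\tfrac1\beta-\varpi+s^\ell\cdot\nabla\varphi+(F^\ell-\nabla\varphi)\cdot\mathsf J}+O_\eps(\ell/N).
\]
By monotonicity of $DW$, for every vector $F$,
\begin{multline*}
-j_M(F)+DW(F)\cdot\nabla\varphi+(F-\nabla\varphi)\cdot\mathsf J\\
\le(F-\nabla\varphi)\cdot\big(\mathsf J-DW(\nabla\varphi)\big)+C_\eps(1+|F|)1_{\{F\cdot DW(F)>M\}} .
\end{multline*}
For $F=F^\ell$ the last term has mean at most $C_\eps M^{-1/2}$.
We use \eqref{eq:ob1} and \eqref{eq:ob2}, and let $N$, $\ell$ and $M$ tend to infinity in this order. The result is
\[
\limsup_{N\to\infty}\E\|h^N(t)-\varphi(t)\|_2^2\le\|h_0-\varphi(0)\|_2^2+C\|\mathsf J-DW(\nabla\varphi)\|_{L^2((0,t)\times\T^d)},
\]
with $C$ independent of $\eps$. As $\eps\to0$, the right side tends to zero because $DW$ is Lipschitz, and $\varphi(t)\to h(t)$ in $L^2$.
The subsequence was extracted from an arbitrary one, so the theorem follows.
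\end{proof}

\section{Crystals at Low Temperature}\label{sec:low}
We now verify stability for frame indifferent interactions. Let $m=d$, and let $\mathcal V$ be the space $(\R^d)^R$ modulo constants, with a Euclidean norm.
Matrices are viewed as elements of $\mathcal V$. We assume
\begin{equation}\label{eq:L}\tag{L}
\begin{gathered}
U\in C^\infty,\qquad\sup|D^kU|<\infty\ \text{ for }k\ge2,\qquad U(Oy)=U(y)\ \text{ for }O\in SO(d),\\
U(I)=0,\qquad U(y)\ge c\operatorname{dist}^2(y,SO(d)).
\end{gathered}
\end{equation}
Such a potential satisfies \eqref{eq:U} and is never convex.

We rely on the following theorem of Adams, Buchholz, Koteck\'y and M\"uller \cite[Chapter 2]{ABKM}.
Let $\mathcal Q$ be a positive definite quadratic form on $\mathcal V$, and let $\varsigma\in(0,1)$.
Let $\mathbf E$ be the Banach space of $C^3$ functions $\mathcal K:\mathcal V\to\R$ with finite norm
\[
\|\mathcal K\|=\sup_{z\in\mathcal V}\sum_{j\le3}|D^j\mathcal K(z)|\,e^{-(1-\varsigma)\mathcal Q(z)/2}.
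\]
Let $\nu_n$ be the Gaussian law with density proportional to $\exp(-\frac12\sum_x\mathcal Q(\tau_xu))$ on $n$-periodic fields modulo constants.
Then there are an odd integer $L>1$ and a ball around $0$ in $\mathbf E$ on which, for $n=L^k$, the functions
\begin{equation}\label{eq:abkm}
\mathcal W_n(\mathcal K)=-n^{-d}\log\int\prod_x\big(1+\mathcal K(\tau_xu)\big)\,d\nu_n(u)
\end{equation}
are $C^\infty$, with every derivative bounded uniformly in $k$.
The use of a discrete null Lagrangian below follows \cite{CDKM,ABKM}.

\begin{theorem}\label{thm:low}
Let $m=d\ge2$ and let $U$ satisfy \eqref{eq:L}. There are $\rho,\beta_0>0$ such that
\[
\cO=\{(F,\beta):\operatorname{dist}(F,SO(d))<\rho,\ \beta>\beta_0\}
\]
is stable and $\Psi\in C^\infty(\cO)$.
Hence Theorem \ref{thm:main} applies to every smooth periodic solution of \eqref{eq:TE} with $F$ a gradient and $(F,\beta)$ in $\cO$.
\end{theorem}

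\begin{proof}
The quadratic form $\mathsf n(H)=(\operatorname{tr}H)^2-\operatorname{tr}H^2$ is a null Lagrangian. For $O\in SO(d)$ we have $\mathsf n(O-I)\ge c|O-I|^2$.
Indeed, $O-I$ splits orthogonally into planar blocks $H_i$ and a zero block. Each $H_i$ has nonpositive trace and satisfies $\mathsf n(H_i)=\operatorname{tr}H_i^TH_i$.

For $z\in\mathcal V$ let $\mathcal N(z)=\int_{[0,1]^d}\mathsf n(\nabla\tilde z)$, where $\tilde z$ is the multilinear interpolation of $z$.
Then $\sum_x\mathcal N(H+\tau_xu)=n^d\mathsf n(H)$ for $n$-periodic $u$.
Write $z=O-I+z'$ with $|z'|=\operatorname{dist}(I+z,SO(d))$. By Young's inequality, $\mathcal N(z)\ge c|O-I|^2-C|z'|^2$.
So for small $a>0$ there is $\kappa>0$ with
\[
\tilde U(z):=U(I+z)+a\mathcal N(z)\ge\kappa|z|^2,\qquad\tilde U(0)=0 .
\]

Let $\mathcal Q(z)=D^2\tilde U(0)(z,z)$, and put
\[
V_{H,\epsilon}(z)=\int_0^1(1-t)D^2\tilde U(H+t\epsilon z)(z,z)\,dt,\qquad\mathcal K_{H,\epsilon}=\exp\big(\tfrac12\mathcal Q-V_{H,\epsilon}\big)-1 .
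\]
For $\epsilon\ne0$ we have $V_{0,\epsilon}(z)=\epsilon^{-2}\tilde U(\epsilon z)$, and $|V_{H,\epsilon}-V_{0,\epsilon}|\le C|H||z|^2$.
Hence $V_{H,\epsilon}\ge\frac\kappa2|z|^2\ge\varsigma\mathcal Q$ for small $H$ and $\varsigma$.
All derivatives of $V$ in $(H,\epsilon,z)$ grow at most polynomially in $z$.
Therefore $(H,\epsilon)\mapsto\mathcal K_{H,\epsilon}\in\mathbf E$ is smooth near $(0,0)$, and $\mathcal K_{0,0}=0$.

In the periodic partition function at $F=I+H$, replace $u$ by $\epsilon u$ with $\epsilon=\beta^{-1/2}$.
The terms linear in $u$ sum to zero, and what remains is \eqref{eq:abkm} with $\mathcal K=\mathcal K_{H,\epsilon}$, up to explicit factors. Define
\[
\tilde W(H)=\beta^{-1}\big(\Psi(I+H,\beta)-\tfrac d2\log\beta\big)+a\,\mathsf n(H).
\]
Lemma \ref{lem:free}(iii) and the Arzel\`a--Ascoli theorem give $\rho_1>0$ and a function $g$, smooth near $(0,0)$, such that for large $\beta$
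\begin{equation}\label{eq:expansion}
\tilde W(H)=\tilde U(H)+\beta^{-1}g(H,\beta^{-1/2})\qquad\text{for }|H|\le\rho_1 .
\end{equation}
This proves smoothness near $F=I$. Comparing $\tilde U$ with $\kappa|z|^2$ in the periodic partition function also gives
\begin{equation}\label{eq:far}
\tilde W(H)\ge\kappa|H|^2-C/\beta\qquad\text{for all }H .
\end{equation}

After decreasing $\rho_1$, formula \eqref{eq:expansion} shows that $\tilde W$ is uniformly convex on $\{|H|\le\rho_1\}$ for large $\beta$.
It also gives $|\tilde W(H)|+|D\tilde W(H)|\le C(|H|+1/\beta)$ there.
Hence, if $|H|$ and $1/\beta$ are small enough,
\[
\tilde W(H')-\tilde W(H)-D\tilde W(H):(H'-H)\ge c|H'-H|^2\qquad\text{for all }H' .
\]
For $|H'|\le\rho_1$ this is the uniform convexity, and for $|H'|>\rho_1$ it follows from \eqref{eq:far}.
Put $H'=H+\nabla\varphi$ and integrate. The null Lagrangian drops out, and we obtain \eqref{eq:sqc} at $F=I+H$.
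Finally, $\Psi(OF,\beta)=\Psi(F,\beta)$ carries both properties to a neighbourhood of $SO(d)$.
\end{proof}

\begin{remark}[Non-convexity]
For large $\beta$ the function $\Psi(\cdot,\beta)$ in Theorem \ref{thm:low} is not convex.
A convex frame indifferent function is minimal at $F=0$, so it is nondecreasing along the ray $\{tI:t\ge0\}$.
By \eqref{eq:expansion}, $\Psi(tI,\beta)>\Psi(I,\beta)$ for a fixed $t$ slightly below $1$ and large $\beta$.
\end{remark}

\begin{remark}[Existence of strong solutions]
Since $\Phi_{\beta\beta}<0$, the entropy $\eta$ can replace $\beta$ as a variable, and it is constant in time along smooth solutions.
Then \eqref{eq:TE} becomes a quasilinear wave system for $\bar y$.
Its elasticity tensor dominates $\Psi_{FF}/\beta$, which satisfies the strict Legendre--Hadamard condition by \eqref{eq:sqc}.
In the setting of Theorem \ref{thm:low}, the classical local theory \cite{HKM} therefore provides a strong solution for all smooth data with values in $\cO$.
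Remark \ref{rem:data} provides matching microscopic data.
\end{remark}

\end{document}
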